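\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{Small exotic 4--manifolds with $b_2^+=b_2^-=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $S^2\times S^2$ carries infinitely many smooth structures,
including an exotic symplectic one. The examples contain a genus--2 surface
with simply connected complement, and summing along it gives infinite
families for every odd value of $b_2^+$.
\end{abstract}

\maketitle

\section{Introduction}

The smaller the second Betti number of a simply connected 4--manifold, the
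harder it has been to find exotic smooth structures on it. Stipsicz and
Szab\'o \cite{SS} found infinitely many on $3\cp\#9\cpb$. Akhmedov and Park
\cite{AP} later reached $3\cp\#4\cpb$ and $\cp\#2\cpb$. In signature zero,
after work with Hamada \cite{BH}, Baykur \cite{B1} recently obtained infinite
families on $3\cp\#3\cpb$ and $3(S^2\times S^2)$.

For $b_2=2$ less is known. Exotic copies of $S^2\times S^2$ were proposed in
the preprints \cite{AP2,W}. To our knowledge these have not been confirmed,
and Baykur \cite{B2} has shown that some of the simplest candidates are
aspherical. Assuming a computation announced by OpenAI for certain homotopy
4--spheres, Akhmedov and Park \cite{AP3} deduce that connected sum with these
spheres changes the smooth structure of $S^2\times S^2$. Those sums are not
symplectic and fall into at most four oriented diffeomorphism types. We prove
the following, with no such assumption.

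\begin{thm}\label{t:main}
There are infinitely many pairwise nondiffeomorphic smooth 4--manifolds
homeomorphic to $S^2\times S^2$. One of them is symplectic, is not
diffeomorphic to $S^2\times S^2$, and contains a symplectic genus--2 surface
of square zero with simply connected complement.
\end{thm}

A surface of this kind was found in an exotic $\cp\#2\cpb$ by Baldridge and
Kirk \cite{BK}. As in their paper, it lets one pass to larger manifolds.

\begin{thm}\label{t:all}
For all odd $m\geq1$ and all $k\geq0$, the manifold
$m(S^2\times S^2)\#k\cpb$ has infinitely many smooth structures,
distinguished by their Seiberg--Witten invariants.
\end{thm}

The main theorem of \cite{SS} is the case $(m,k)=(3,6)$. The new case is
$(1,0)$, and we derive all the others from it. Together with \cite{B1}, this
gives infinitely many smooth structures on every closed, simply connected
smooth 4--manifold with signature zero and odd $b_2^+$, except for
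$\cp\#\cpb$. We were not able to treat that manifold, nor $3\cp\#2\cpb$.

We build the examples from two copies of a bielliptic surface, one of them
blown up once, using Symington's 3--fold sum \cite{Sy} along tori and then
one torus surgery. The configuration of tori was suggested by the
arrangements of Hirzebruch \cite{H} and of Di Cerbo and Stover \cite{DS}.
We prove simple connectivity by excluding nonabelian simple quotients, so no
presentation of the fundamental group is needed. The smooth structures are
then distinguished by the method of Fintushel, Park and Stern \cite{FPS}.

\section{An elliptic fibration and its fundamental groups}

Put $\rho=e^{2\pi i/3}$, $\OO=\Z[\rho]$, $z_0=(1-\rho^2)/9$ and
$\OO'=(1-\rho)^{-1}\OO=3z_0\OO$. Let $\Lambda\subset\C^2$ be the lattice
generated by the vectors $(\zeta,\zeta)$ with $\zeta\in\OO'$ and
$(0,\lambda)$ with $\lambda\in\OO$. The map
\[
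g(z,w)=(\rho^{-1}z,\ w+\tfrac13)
\]
normalizes $\Lambda$, and $g^3\in\Lambda$. Since $\frac13\notin\OO'$, it
generates a free $\Z_3$--action on $\widetilde S=\C^2/\Lambda$. The quotient
$S$ is a bielliptic surface. Its fundamental group
$\langle\Lambda,g\rangle$ is solvable. We write
$\chi\colon\pi_1(S)\to\Z_3$ for the character with kernel $\Lambda$.

The three elliptic curves
\[
C_k=\{w=\rho^kz+k/3\}\subset\widetilde S\qquad(k=0,1,2)
\]
are permuted cyclically by $g$. The coordinates $z$ and $x=w-z$ identify
$\widetilde S$ with $\C/\OO'\times\C/\OO$. In them $C_0=\{x=0\}$, while $C_1$
and $C_2$ are graphs of isomorphisms, meeting $C_0$ at the distinct points
$z=z_0$ and $z=\rho z_0$. Thus the common image $C\subset S$ of the $C_k$ is
an immersed torus with trivial normal bundle and exactly one node, so
$C^2=2$. A loop in $C$ which switches branches once at the node has
$\chi\neq0$.

The coordinate $z$ defines an elliptic fibration $f\colon S\to S^2$ with
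three fibers of multiplicity three, over $z=0,\pm\frac13$. Let $F_0$ and $F$
be the reduced fibers over $0$ and $\frac13$. Each meets $C$ transversally in
one point. Let $B$ be the regular fiber over $z_0$. It passes through the
node and meets $C$ in one further point. In the coordinate $w$,
\[
B=\C/\langle\rho^2,\rho\rangle,\qquad
F=\C/\langle\rho^2,\rho/3\rangle,\qquad
F_0=\C/\langle\rho^2,1/3\rangle.
\]
Every element of $\pi_1(S)$ acts on $w$ by a translation. Those acting
trivially form the subgroup $\OO\times0$, which is the commutator subgroup.
Three times the translation vector therefore identifies $H_1(S)$ with $\OO$,
and the homology groups of the (normalized) curves become
\begin{equation}\label{e:lattices}
H_1(C)=(1-\rho)\OO,\qquad H_1(B)=\langle3\rho^2,3\rho\rangle,\qquad
H_1(F)=\langle3\rho^2,\rho\rangle.
\end{equation}
Note that $H_1(C)$ is the kernel of $\chi$ on $H_1(S)$.

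In the covering space $\C\times\C/\OO$ of $S$, the fiber over $z$ meets the
preimage of $C$ in the points $p_k(z)=\rho^kz+k/3$. Let $P_z$ be the fiber
with these points removed. Define the \emph{height}
$h(w)=\operatorname{Re}w-\operatorname{Im}w/\sqrt3$, so that $h(1)=1$ and
$h(\rho^2)=0$. Along the segment $\gamma=[z_0,\frac13]$ the heights of
$p_0,p_1,p_2$ vary linearly from $(\frac19,\frac19,\frac79)$ to
$(\frac13,0,\frac23)$. Hence, if $a$ denotes the circle $\{h=\frac12\}$, then
\[
A=\gamma\times a
\]
is an embedded annulus in $S-C$, with one boundary circle on $B$ and the
other on $F$. We also write $\gamma$ for the arc $f(A)$.

Let $Y$ be the blow--up of $S$ at the node, with exceptional sphere $E$.
Proper transforms keep their names. In $Y$ the tori $B,C,F$ form a chain,
with squares $-1,-2,0$. Set
\[
U=Y-(B\cup C\cup F\cup F_0\cup A),\qquad V=Y-(C\cup f^{-1}(\gamma)).
\]
Notice that $E$ is not removed in the definition of $U$. Let
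$\Pi\subset\pi_1(U)$ be the image of $\pi_1(P_z)$ for a generic $z$. The rest
of this section collects the facts we need about these groups.

\begin{lem}\label{l:phi}
Let $\widetilde U$ be the complement in $\widetilde S$ either of
$C_0\cup C_1\cup C_2$ or of $C_0\cup C_1\cup C_2\cup\{z=0\}$. Let
$\Phi\subset\pi_1(\widetilde U)$ be the image of the fundamental group of a
fiber of $x$ close to $C_0$. Then $\Phi$ is normal, contains the meridians of
$C_1$, and commutes with a meridian of $C_0$. Moreover, $\Phi$ and its image
under either of $g^{\pm1}$ generate $\pi_1(\widetilde U)$.
\end{lem}

\begin{proof}
The map $x$ is an algebraic submersion of $\widetilde U$ onto $\C/\OO-\{0\}$
with connected fibers. So $\Phi$ is the kernel of the induced surjection of
fundamental groups \cite[Lemma~1.5]{N}. The fiber has a puncture on $C_1$,
and $x$ is a product over a small punctured disk about $0$. Finally,
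$g^{\pm1}$ takes the fiber to a punctured translate of $C_1$ or $C_2$, which
$x$ maps homeomorphically onto a cofinite subset of the base.
\end{proof}

\begin{lem}\label{l:pi}
{\rm(a)} The subgroup $\Pi$ is normal in $\pi_1(U)$, and
$\pi_1(V-F_0)\to\pi_1(U)$ is onto.

{\rm(b)} Let $z\notin\gamma$ be close to $z_0$, and let $\delta\subset P_z$
bound a small disk containing the two punctures near the node. In $\pi_1(U)$
the loop $\delta$ is a meridian of $B$, and it commutes with every loop in
$P_z$ that avoids $a$ and the interior of this disk.
\end{lem}

\begin{proof}
The complement of $V-F_0$ in $U$ is $U\cap f^{-1}(\gamma)$. This is a
3--manifold with boundary $U\cap E$, and it is connected because $a$ is
nonseparating. Any intersection of a loop with it can be slid off across
the boundary, which proves surjectivity. Since $V-F_0$ is a bundle over an
orbifold with regular fiber $P_z$, normality follows.

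For (b), center the coordinates at the node and use the chart $z=st$, $w=t$
on $Y$, in which $B=\{s=0\}$ and $E=\{t=0\}$. On a small torus where $|s|$
and $|t|$ are constant, $\delta$ is the difference of the meridians of $E$
and $B$. The meridian of $E$ bounds a disk in $U$. The meridian of $B$
commutes with the stated loops, because they lie in a part of $U$ which is a
punctured disk bundle over a subset of $B-a$.
\end{proof}

\begin{prop}\label{p:simple}
No homomorphism from $\pi_1(U)$ to a nonabelian simple group $Q$ maps $\Pi$
onto $Q$.
\end{prop}

\begin{proof}
Suppose there is one. We use the same letter for a loop and for its image in
$Q$. An element which centralizes the image of $\Pi$ is trivial in $Q$. This
applies to a meridian of $F_0$, so we also obtain a homomorphism
$\pi_1(V)\to Q$.

\emph{Step 1: the two meridians of $C$ at the node commute in $Q$.}
Consider the embedded parallelogram
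\[
\Omega=\{-\tfrac1{10}\leq h\leq\tfrac45,\quad
-\tfrac15\leq\operatorname{Im}w\leq\tfrac12\}\subset\C/\OO,
\]
and take its lower left corner in $P_0$ as base point. The straight paths
with displacements $\rho^2$ and $\frac13$ give loops $\alpha,\beta$ which
generate $\pi_1(F_0-C)$. Since $P_0$ covers $F_0-C$, they generate $Q$. For
$j=0,1,2$ let $\mu_j$ run along the bottom of $\Omega$, go vertically up to
the puncture $j/3$, circle it clockwise and return. Then
\[
\beta\mu_0\beta^{-1}=\mu_1,\qquad \beta\mu_1\beta^{-1}=\mu_2,
\]
and $\Delta=\mu_0\mu_1\mu_2$ is the boundary of $\Omega$.

Move $z$ along the straight segments from $0$ towards $z_1=\rho^2z_0$ and
$z_2=-2\rho z_0$. Both endpoints are equivalent to $z_0$. These segments, and
all lifts of $\gamma$, are unions of edges of the triangular tiling with
vertex set $z_0\OO$. The other vertices on the segments, $0$ and $-\rho z_0$,
are equivalent to neither end of $\gamma$. Hence the segments meet lifts of
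$\gamma$ only at $z_1$ and $z_2$.

With $\eta=i\sqrt3/9$, the punctures $(p_0,p_1,p_2)$ move linearly from
$(0,\frac13,\frac23)$ to
\[
(-\eta,\ \tfrac12+\tfrac\eta2,\ \tfrac12+\tfrac\eta2)\quad\text{at }z_1,
\qquad
(\tfrac13-\eta,\ \tfrac13+2\eta,\ \tfrac13-\eta)\quad\text{at }z_2.
\]
They stay inside $\Omega$, and their real parts keep their order until the
end. The loop $\delta$ of Lemma~\ref{l:pi} is therefore $\mu_1\mu_2$ at
$z_1$. At $z_2$ it is $\mu_0\mu_2$, since $p_0$ and $p_2$ meet below $p_1$.

In both cases the node has height $\frac49$. Deck transformations translate
$w$, so the corresponding lift of $a$ has height
$\frac49+(\frac12-\frac19)=\frac56$. It misses both $\Omega$ and $\alpha$.
Lemma~\ref{l:pi}(b) now shows that the subgroup
$J=\langle\mu_1\mu_2,\mu_0\mu_2\rangle$ of $Q$ commutes with $\alpha$ and
with $\Delta$.

The group $H=\langle\mu_0,\mu_1,\mu_2\rangle$ is generated by $J$ and
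$\Delta$, so $\Delta$ is central in $H$. Consequently the commutator
subgroups satisfy
\[
H'=J'=\langle\mu_0,\mu_1\rangle'=\langle\mu_1,\mu_2\rangle'.
\]
Thus $H'$ is centralized by $\alpha$ and normalized by $\beta$, so it is
normal in $Q$. If $H'=Q$, then $\alpha=1$ and $Q$ is cyclic, which is absurd.
Hence $H'=1$, and in particular $[\mu_1,\mu_2]=1$.

\emph{Step 2: the meridians of $C$ are trivial in $Q$.}
The preimage $\widetilde V$ of $V$ in $\widetilde S$ is obtained from
$\widetilde U=\widetilde S-\bigcup C_k$ by deleting the fibers of $z$ over a
tripod, the preimage of $\gamma$. Its three tips lie under the three nodes.
Take a disk neighborhood of the tripod and a section of $\widetilde U$ over
it, with boundary loop $\sigma$. Join a boundary point of the disk to the
tips by disjoint arcs which otherwise avoid the tripod.

By the Zariski--van Kampen theorem,
$\pi_1(\widetilde V)\to\pi_1(\widetilde U)$ is onto, with kernel normally
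generated by $\sigma$ and the three commutators of meridians at the ends of
these arcs. The commutators are conjugate in $\pi_1(V)$ to
$[\mu_1,\mu_2]^{\pm1}$, so they vanish in $Q$. The loop $\sigma$ acts on the
fiber group by a product of three full twists, and each twist is the identity
modulo the corresponding commutator. So $\sigma$ is central in $Q$, hence
trivial.

We obtain a surjection $\pi_1(\widetilde U)\to Q$. The normal subgroup $\Phi$
of Lemma~\ref{l:phi} has image $1$ or $Q$. In the first case $\mu_1=1$. In
the second case $\mu_0$ is central, so $\mu_0=1$. The $\mu_j$ are conjugate,
so all of them vanish. Then $Q$ is a quotient of $\pi_1(\C/\OO)=\Z^2$, a
contradiction.
\end{proof}

\section{The construction for $b_2^+=b_2^-=1$}

We begin with the 3--fold sum of Symington \cite{Sy}; see also \cite{TMZ}.
We recall the proof, since we apply the operation to a manifold glued partly
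to itself.

Let $M$ be a closed, possibly disconnected symplectic 4--manifold. Let
$D\subset M$ be a closed immersed symplectic surface whose only singularities
are three orthogonal double points $q_i$, $i\in\Z_3$. Mark the two preimages
of $q_i$ on the normalization of $D$, and call them $s_i^+$ and $s_{i+1}^-$.
Replacing the points of $D$ by their normal circles gives a compact manifold
$\widehat M$ with interior $M-D$. It has one boundary face for each component
of the normalization, and a corner torus for each $q_i$.

\begin{prop}\label{p:sum}
Suppose that the components of the normalization are matched in pairs of
equal area, by orientation preserving diffeomorphisms which match $s_i^+$
with $s_i^-$. Suppose that in each pair the sum of the two normal Euler
numbers is minus the number of marked points on either member. Then the
faces of $\widehat M$ can be glued by circle bundle maps, covering the given
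diffeomorphisms up to isotopy, to form a closed symplectic 4--manifold. The
three corners become a single torus $\Theta$.
\end{prop}

\begin{proof}
In action--angle coordinates the symplectic form extends to $\widehat M$, and
on each face it is the pull--back of the area form of the surface. Put
$v_0=(1,0)$, $v_1=(0,1)$, $v_2=(-1,-1)$. Consecutive vectors form a basis of
$\Z^2$, so the $i$th corner is modeled on
$\operatorname{cone}(v_i,v_{i+1})\times T^2\subset T^*T^2$. The three cones
fill the plane. This prescribes a symplectic gluing near the corners.

By Moser's theorem we may take the diffeomorphisms to be area preserving and
to agree with this model near the marked points. Since $v_0+v_1+v_2=0$, the
model identifies the normal framings at $s_i^+$ and $s_i^-$ with one twist.
The obstruction to extending the bundle map over a pair with Euler numbers
$e,e'$ and $k$ marked points is therefore $e+e'+k=0$. (To check the sign, cut
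the moment triangle of $\cp$ along three rays parallel to its sides. Each cut
matches a $0$--sphere with a $(-1)$--sphere.)

Any such extension preserves the 2--forms on the faces. The symplectic collar
theorem, applied relative to the corners, completes the gluing.
\end{proof}

In this proof the bundle maps can be altered by any $S^1$--valued function
which is trivial near the marked points. Product collars given in advance
over part of a face can be retained.

We apply the proposition to $M=Y\sqcup S'$ and $D=B\cup C\cup F\cup C'$. Here
$S'$ is a second copy of $S$, not blown up, and primes denote objects in it.

Give $S$ the form $\kappa\omega_z+\omega_w$, where $\omega_z,\omega_w$ are
the flat area forms, scaled so that $F$ has area $1$ and $B$ has area $3$.
Choose a disk in $B$ of area greater than $2$ which contains the node and
misses $a$ and the other point of $B\cap C$. Identify it with a round disk by
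an area preserving map that is a translation near the node and sends the node
to the center. Take its product with a sufficiently small disk about $z_0$.
For large $\kappa$ this product contains a standard ball of capacity greater
than $2$, meeting $B\cup C$ in three complex lines through the origin. Blow
up with weight $2$. Then $B$ and $F$ have equal areas in $Y$, and the form is
unchanged near the annulus $A$, which is Lagrangian.

Give $S'$ a flat K\"ahler form. Perturb $C$ and $C'$ so that the node of $C'$
and their intersections with $B,F,F_0,F_0'$ are orthogonal
\cite[Lemma~2.3]{G}. Scale $S'$ so that $C$ and $C'$ have equal areas.

Choose a diffeomorphism $\phi\colon B\to F$ which matches the points on $C$
and is the identity in the coordinate $w$ near $a$. Choose a diffeomorphism
$\psi$ from $C$ to the normalization of $C'$ which sends $C\cap B$ and
$C\cap F$ to the preimages of the node, and $C\cap F_0$ to $C'\cap F_0'$.
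Both are to preserve orientation. The sums of Euler numbers are $-1+0$ and
$-2+0$, as required, so we get a closed symplectic manifold $X$ with
\[
e(X)=e(Y-B\cup C\cup F)+e(S'-C')=3+1=4.
\]
The glued faces form two \emph{walls} in $X$: the wall $W_B$ over $B\cong F$
and the wall $W_C$ over $C\cong C'$. Collapsing their circles gives a map from
$X$ to the singular space $X_0=M/(\phi,\psi)$.

We need three surfaces in $X$, all of square zero. As $a$ is nonseparating,
we can choose the bundle map to be constant near $a$ and to match the two
ends of $A$. Then $A$ closes up to a Lagrangian torus $T$. The part of $W_B$
over a circle in $B$ meeting $a$ once is a torus $R$ with $R\cdot T=1$. The
punctured tori $F_0$ and $F_0'$ join to a symplectic surface $\Sigma$ of
genus two, disjoint from $T$ and $R$. Let $\tau\subset T$ be a simple closed
curve obtained by closing up an arc across $A$.

\begin{lem}\label{l:homology}
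There is a class $\xi\in H_2(X-T)$ with $\xi^2=0$ and $\xi\cdot\Sigma=1$. For
suitable $\phi$ and $\psi$, we have $H_1(X-T\cup\Sigma)\cong H_1(X)\cong\Z$,
generated by $\tau$.
\end{lem}

\begin{proof}
Consider the cohomology classes dual to $F_0$ in $Y$ and to $C'-F_0'$ in
$S'$. They have degree $0$ on $B$ and $F$, and degree $1$ on $C$ and $C'$. By
Mayer--Vietoris they come from a class on $X_0$. Let $\xi_0$ be the dual of
its pull--back to $X$. Then $\xi_0^2=0+0$, $\xi_0\cdot\Sigma=0+1$, and
$\xi_0\cdot R=0$ because $R$ collapses to a circle. The class
$\xi=\xi_0-(\xi_0\cdot T)R$ is orthogonal to $T$, so it comes from $X-T$, and
it has the stated properties. The classes $R$ and $\xi$ also show that
removing $T\cup\Sigma$ does not change $H_1$.

The circle fiber of $W_C$ bounds the punctured $F_0'$. By
Lemma~\ref{l:pi}(b), the fiber of $W_B$ is then nullhomologous too. Hence
$H_1(X)=H_1(X_0)$, and this is the quotient of $H_1(Y)\oplus H_1(S')$ by the
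identifications $\phi_*$ and $\psi_*$.

The elements $u=\rho-\rho^2$ and $r=2\rho-3\rho^2$ form a basis of $\OO$, and
$H_1(C)=\langle u,3r\rangle$ by \eqref{e:lattices}. The map $\phi_*$ fixes
$[a]=3\rho^2$. After composing $\phi$ with Dehn twists parallel to $a$, we
may assume $\phi_*(3\rho)=\rho+3\rho^2$. Choose $\psi$ with $\psi_*(u)=3r'$
and $\psi_*(3r)=-u'$. The relations are then
\[
r=0,\qquad u=3r',\qquad u'=0.
\]
So $H_1(X)=\Z$, generated by $r'$. The image of $H_1(Y)$ is $3\Z$, and
$H_1(S')\to\Z\to\Z_3$ is $\pm\chi$.

Fix an arc $c\subset C$ between the two marked points. In $X_0$, the curve
$\tau$ is homologous to the sum of $\pm\psi(c)$ and a loop in $Y$ which does
not depend on $\psi$. Since $\chi(\psi(c))\neq0$, the integer $[\tau]$ is
prime to $3$. Now precompose $\psi$ with a map that pushes one marked point
around a loop of class $ku$. This leaves $\psi_*$ unchanged and changes
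$[\tau]$ by $\pm3k$, so we can arrange $[\tau]=\pm1$.
\end{proof}

Fix such $\phi$ and $\psi$, and put $G=\pi_1(X-T\cup\Sigma)$.

\begin{prop}\label{p:perfect}
The group $G$ has no nontrivial perfect quotient.
\end{prop}

\begin{proof}
Take a base point on $\Theta$, and put $U'=S'-(C'\cup F_0')$. Both boundary
tori of $W_C$ are identified with $\Theta$. Let $y$ be a loop in $W_C-\Sigma$
which leaves the base point at the end over $C\cap F$ and returns at the end
over $C\cap B$. We use the images in $G$ of the following groups:
\begin{itemize}
\item $G_1$, from $\pi_1(U)$ based at the corner $C\cap B$, and its normal
subgroup $\Pi$;
\item $G_2$, from $\pi_1(U')$ based at the corner of the node;
\item $N$, from $\pi_1(W_B-T)$;
\item $L$, from $\pi_1(W_C-\Sigma)$ based at the end over $C\cap B$.
\end{itemize}
Then $y\in G_2$ and $L\subset G_1\cap G_2$. Basing $U$ at the corner
$C\cap F$ instead gives the groups $yG_1y^{-1}$ and $y\Pi y^{-1}$. The walls
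remain connected after removing $T\cup\Sigma$, so every point where a loop
crosses a wall can be dragged to the base point. Hence
$G=\langle G_1,G_2\rangle$.

We claim that
\begin{equation}\label{e:nested}
y\Pi y^{-1}\subset N\subset\Pi.
\end{equation}
A regular fiber $P_z$ close to $F$ and not over $\gamma$ lies in a collar of
$W_B-T$, which gives the first inclusion. For the second, view the wall from
the side of $B$. Since $a$ is nonseparating, $\pi_1(W_B-T)$ is generated by
the meridian of $B$ and by a section over $B-(C\cup E)$ which misses $T$.
Such a section is provided by a nearby fiber, and the meridian lies in $\Pi$
by Lemma~\ref{l:pi}(b). This proves \eqref{e:nested}.

Thus the subgroups $\Pi_n=y^{-n}\Pi y^n$ increase with $n$. Their union
$\Pi_\infty$ is normalized by $y$. We show that it is normal in $G$.

Apply Lemma~\ref{l:phi} to the triple cover of $U'$. Lift the base point so
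that the end of $W_C$ defining $L$ lies along $C_0$. The image of $\Phi$ in
$G$, which we again call $\Phi$, then lies in $L$ and so normalizes $\Pi$.
As $\chi(y)\neq0$ and $\chi(y^3)=0$, the lemma shows that
$G_2=\langle\Phi,y\rangle$ and that $y^3$ normalizes $\Phi$. It follows that
$\Phi=y^{-3n}\Phi y^{3n}$ normalizes $\Pi_{3n}$ for all $n$. Therefore $G_2$
normalizes $\Pi_\infty$.

The quotient of $\pi_1(V-F_0)$ by the fiber group is the fundamental group of
the base orbifold. The part of $C$ over this orbifold is its connected triple
cover defined by $\chi$. By Lemma~\ref{l:pi}(a), the subgroup $\Pi L$
therefore contains the image of every loop in $U$ with $\chi=0$. The
character $\chi$ is nonzero on $\pi_1(F)$, and the face over $F$ contributes
the subgroup $y^{-1}Ny$ of $G_1$. So $G_1=\langle\Pi,L,y^{-1}Ny\rangle$, and
\eqref{e:nested} gives $G=\langle\Pi_\infty,G_2\rangle$. Hence $\Pi_\infty$
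is normal, and $G_2$ maps onto $G/\Pi_\infty$.

Next we check that $G/\Pi_\infty$ is solvable. The meridians of $B,C,F,C'$
and $A$ are all conjugate into $N$, so they vanish in this quotient. The map
from $\pi_1(U)$ to $G/\Pi_\infty$ consequently factors through
\[
\pi_1(S-F_0)/\langle\!\langle\pi_1(F)\rangle\!\rangle\cong\Z_3,
\]
the orbifold group of a disk with one cone point. The meridian of $F_0$ runs
three times around the boundary of that disk, so it vanishes as well. It is
also a meridian of $\Sigma$, and thus of $F_0'$. Therefore $G/\Pi_\infty$ is
a quotient of the solvable group $\pi_1(S')$.

A nontrivial finitely generated perfect group has a nonabelian simple
quotient. Suppose that $G$ has such a quotient $Q$. The normal subgroup
$\Pi_\infty$ must map onto $Q$. Since $Q$ is finitely generated, some $\Pi_n$
maps onto $Q$, and then so does its conjugate $\Pi$. This contradicts
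Proposition~\ref{p:simple}.
\end{proof}

Push $\tau$ to the boundary of a tubular neighborhood $\nu T$ using the
Lagrangian framing, and let $\mu_T$ be the meridian of $T$. For $n\in\Z$
define
\[
Z_n=(X-\nu T)\cup(T^2\times D^2),
\]
where $\partial D^2$ is glued to $\tau+n\mu_T$. For $n=1$ this is a Luttinger
surgery \cite{ADK}, so $Z_1$ is symplectic and $\Sigma\subset Z_1$ is a
symplectic surface.

\begin{prop}\label{p:homeo}
For every $n$, the manifold $Z_n$ is homeomorphic to $S^2\times S^2$, and
$Z_n-\Sigma$ is simply connected.
\end{prop}

\begin{proof}
The group $\pi_1(Z_n-\Sigma)$ is the quotient of $G$ by one relation. By
Lemma~\ref{l:homology} this relation kills the abelianization, so the group
is trivial by Proposition~\ref{p:perfect}. Thus $Z_n$ is simply connected,
and $e(Z_n)=4$ gives $b_2(Z_n)=2$. The classes $\Sigma$ and $\xi$ span a
hyperbolic plane, and Freedman's classification \cite{F} applies.
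\end{proof}

The Seiberg--Witten invariant of $Z_n$ is taken in the small perturbation
chamber. Since $b_2^-\leq9$, it is a diffeomorphism invariant with finite
support.

\begin{thm}\label{t:sw}
There are classes $k_n\in H^2(Z_n;\Z)$ and an integer $d$ such that
$|SW_{Z_n}(k_n)|=|n+d|$ for all $n$.
\end{thm}

\begin{proof}
We have $b_2(X)=4$, and $(\Sigma,\xi)$ and $(T,R)$ span orthogonal hyperbolic
planes. So $b_2^+(X)=2$, and the canonical class satisfies $K^2=8$. By Taubes
\cite{T1,T2}, $SW_X(K)=\pm1$, and every basic class $k\neq\pm K$ has
$|k\cdot\omega|<K\cdot\omega$. The torus $T$ is Lagrangian and nontorsion in
homology, so $K$ is the only basic class of the form $K+2jT$.

The core torus of the surgery is nullhomologous in $Z_n$, as it misses
$\Sigma$ and $\xi$. Hence the canonical spin$^c$ structure on $X-\nu T$
extends uniquely over $Z_n$. Let $k_n$ be the class of this extension. The
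surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS}, in the form used in
\cite[Theorem~1]{FPS}, states that with suitable orientations
\[
SW_{Z_n}(k_n)=SW_{Z_0}(k_0)+n\sum_{j\in\Z}SW_X(K+2jT).
\]
The sum on the right is $\pm1$.
\end{proof}

\begin{cor}\label{c:distinct}
The manifolds $Z_n$ represent infinitely many diffeomorphism types. \qed
\end{cor}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In view of Proposition~\ref{p:homeo} and Corollary~\ref{c:distinct}, it
remains to see that $Z_1$ is not diffeomorphic to $S^2\times S^2$. The
symplectic surface $\Sigma$ minimizes the genus in its homology class
\cite{OS}, and this class is primitive of square zero. In $S^2\times S^2$
every such class is represented by a sphere.
\end{proof}

\subsection{4--manifolds with $b_2^+\geq3$}

We now prove Theorem~\ref{t:all}, using a standard building block; compare
\cite{FPS,BK}. Write $m=2\ell+1$ and suppose $\ell\geq1$. Let
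$a_1,b_1,a_2,b_2$ and $c_i,d_i$ be standard systems of curves on the closed
surfaces $\Sigma_2$ and $\Sigma_\ell$. In $\Sigma_2\times\Sigma_\ell$ perform
Luttinger surgeries with coefficient one on the disjoint tori $a_1\times c_i$
and $a_2\times d_i$, along $c_i$ and $d_i$ respectively. Let $Z_{n,\ell}$ be
the fiber sum of the result with $Z_n$, along $\Sigma_2\times\{pt\}$ and
$\Sigma$.

Since $Z_n-\Sigma$ is simply connected, the loops in $\Sigma_2\times\{pt\}$
and the meridian of this surface die in the sum. The dual tori
$b_1\times d_i$ and $b_2\times c_i$ express the meridians of the surgery tori
as commutators involving conjugates of $b_1$ and $b_2$, so these meridians
die too. The surgeries then kill $c_i$ and $d_i$, and hence
$\pi_1(Z_{n,\ell})=1$.

The Euler characteristic gives $b_2=4\ell+2$. One hyperbolic pair consists of
$\Sigma$ and the sum of $\xi$ with $\{pt\}\times\Sigma_\ell$. Another $2\ell$
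are given by parallel copies of $(b_1\times c_i,\,a_1\times d_i)$ and
$(b_2\times d_i,\,a_2\times c_i)$. So $Z_{n,\ell}$ is homeomorphic to
$m(S^2\times S^2)$.

The same sum formed with $X$ in place of $Z_n$ is symplectic \cite{G} and
contains the Lagrangian torus $T$ and its dual $R$. The proof of
Theorem~\ref{t:sw} therefore shows that the Seiberg--Witten invariants of
$Z_{n,\ell}$ are unbounded as $n$ varies. Put $Z_{n,0}=Z_n$. By the blow--up
formula the invariants of $Z_{n,\ell}\#k\cpb$ are unbounded too, for all
$\ell,k\geq0$; when $\ell=0$, a change of chamber alters them by at most one.
Each fixed manifold has only finitely many values, so this proves
Theorem~\ref{t:all}. \qed

\end{document}
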